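\documentclass[11pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The Yamabe Invariant of Closed Three-Manifolds]{A Poincar\'e--Einstein Two-Point Estimate and the Yamabe Invariant of Closed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the Yamabe invariant of every closed three-manifold that admits positive scalar curvature. It equals $n^{-2/3}\sigma(S^3)$, where $n$ is the largest order of a finite subgroup of the fundamental group, and it is attained only by round classes on spherical space forms. Together with Perelman's work, this determines the invariant of all closed orientable three-manifolds. The same formula holds for quotients by arbitrary finite group actions. The main new step is a quantitative form of the Witten--Yau theorem. It locates the test function attached to a point of a Poincar\'e--Einstein filling, and allows the recently constructed equivariant fillings of $S^3$ to be used on manifolds with infinite fundamental group.
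\end{abstract}

\maketitle

\section{Introduction}

For a metric $h$ on a closed three-manifold $M$, put
\[
E_h(f)=\int_M \big(8|\nabla f|^2+R_hf^2\big)\,dv_h,\qquad Q_h(f)=\frac{E_h(f)}{\|f\|_{L^6}^2}.
\]
The Yamabe constant is $Y(M,[h])=\inf_{f\neq0} Q_h(f)$, and the Yamabe invariant is $\sigma(M)=\sup_h Y(M,[h])$. Thus $\sigma(S^3)=6\omega_3^{2/3}$ with $\omega_3=2\pi^2$. Perelman's work \cite{Pe} divides the orientable case in two. If $\sigma(M)\le 0$, then $\sigma(M)=-6V^{2/3}$, where $V$ is the total volume of the hyperbolic pieces of $M$ \cite{An06,AIL,KL}. If $\sigma(M)>0$, then
\begin{equation}\label{eq:sum}
M=(S^3/\Gamma_1)\,\#\cdots\#\,(S^3/\Gamma_j)\,\#\,k(S^2\times S^1).
\end{equation}
Schoen \cite{Sc} predicted that $\sigma(S^3/\Gamma)=|\Gamma|^{-2/3}\sigma(S^3)$. Bray--Neves \cite{BN} proved this for $\RP^3$. It was recently proved for all spherical space forms by Loren \cite{Lo} and, independently and with rigidity, for lens spaces by Mazurowski--Wang--Yao--Zhou \cite{MWYZ}. We compute the remaining positive values.

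\begin{theorem}\label{thm:main}
Let $M$ be a closed connected three-manifold, orientable or not, with $\sigma(M)>0$. Let $n$ be the largest order of a finite subgroup of $\pi_1(M)$. Then
\[
\sigma(M)=n^{-2/3}\sigma(S^3).
\]
A conformal class attains $\sigma(M)$ if and only if it contains a metric of constant positive curvature.
\end{theorem}

For the manifold \eqref{eq:sum} we have $n=\max_i|\Gamma_i|$, with $n=1$ if $j=0$. More generally, the theorem shows that $\sigma(M_1\#M_2)=\min\{\sigma(M_1),\sigma(M_2)\}$ whenever both summands have positive invariant.

The proof also covers group actions that are not free. Let a finite group $G$ act smoothly and effectively on $M$, and consider the orbifold $\mc O=M/G$. Metrics and functions on $\mc O$ are $G$-invariant ones on $M$, and $\int_{\mc O}=|G|^{-1}\int_M$. This defines $Y(\mc O,[h])$ and $\sigma(\mc O)$. The orbifold fundamental group $\Lambda$ consists of all lifts of elements of $G$ to the universal cover $\tM$.

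\begin{theorem}\label{thm:orb}
Let $M$ be as in Theorem \ref{thm:main}, let $\mc O=M/G$, and let $n$ be the largest order of a finite subgroup of $\Lambda$. Then $\sigma(\mc O)=n^{-2/3}\sigma(S^3)$. A conformal class attains $\sigma(\mc O)$ if and only if it contains a $G$-invariant metric of constant positive curvature.
\end{theorem}

Theorem \ref{thm:main} is the case $G=1$. In other terms, the $G$-equivariant Yamabe invariant of $M$ is $(|G|/n)^{2/3}\sigma(S^3)$. Upper bounds for this invariant were obtained earlier by Hebey--Vaugon \cite{HV} and Wang--Yao \cite{WaY}.

\subsection*{AI Disclosure}
The arguments and text of this paper were produced by an AI system.

\subsection{Connected Sums and the Yamabe Invariant}
The lower bound for \eqref{eq:sum} is Kobayashi's connected sum inequality \cite{Ko}, so the problem is the upper bound. Akutagawa--Neves \cite{AN} applied inverse mean curvature flow on covering spaces to prove that $\sigma(M)\le\sigma(\RP^3)$ unless $M$ is $S^3$ or a connected sum of $S^2$-bundles over $S^1$. This settles the case $n=2$. To our knowledge, no value was known when $\pi_1(M)$ is infinite and $n\geq3$, for instance for $L(3,1)\#(S^2\times S^1)$.

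The proofs in \cite{Lo,MWYZ} rest on a construction of Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. A point $p$ of a Poincar\'e--Einstein manifold determines a function $\psi_p$ on the boundary with $Q_h(\psi_p)\le\sigma(S^3)$. If a finite group acts on the filling and fixes $p$, then $\psi_p$ descends to the quotient. The required fillings of $S^3$ are obtained in \cite{Lo,MWYZ} by a degree argument, using compactness theorems that build on Chang--Ge \cite{ChG}. We use the results of these recent preprints without reproving them, and we state what we need in Section \ref{sec:fill}.

\subsection{Locating the Test Function}
Let $\Gamma\subset\pi_1(M)$ be finite. As in \cite{AN}, it is enough to find a good test function on a covering space, in our case a compactly supported $\Gamma$-invariant function on $\tM$. We close up a large region of $\tM$ to a three-sphere with a $\Gamma$-invariant metric of positive scalar curvature, and we fill this sphere. The difficulty is that $\psi_p$ might concentrate on the part that was added, where we have no sharp control of the Yamabe quotient.

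We exclude this by showing that, on a boundary of uniformly positive scalar curvature, $\psi_p$ cannot have maxima at two distant points. If a maximum lay far out in one branch of the sphere, its image under $\Gamma$ would be a second maximum far out in another branch. So the maximum stays in a fixed compact part of $\tM$, and $\psi_p$ can be cut off with negligible error.

\subsection{Organization}
Part 1 proves the two-point estimate. Part 2 extends the existence of equivariant fillings from free actions to all finite subgroups of $O(4)$. This extension is not needed for orientable manifolds (Remark \ref{rem:free}). Part 3 proves Theorem \ref{thm:orb}.

\part{A Poincar\'e--Einstein Two-Point Estimate}

\section{Statement and outline}

Let $(X^4,g_+)$ be a connected, smoothly conformally compact manifold with $\Ric_{g_+}=-3g_+$ and boundary $N$. A metric $h$ in the conformal infinity determines a geodesic defining function $x$ and a collar $(0,\eps]\times N$ on which
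\[
g_+=x^{-2}(dx^2+h_x),\qquad h_x=h-x^2\big(\Ric_h-\tfrac14R_hh\big)+O(x^3).
\]
The outward mean curvature of the level set $\Sigma_a=\{x=a\}$ is therefore
\begin{equation}\label{eq:H}
H=\Delta_{g_+}(-\log x)=3+\tfrac14R_h\,a^2+O(a^3).
\end{equation}
For $p\in X$ set $r=d_{g_+}(p,\cdot)$ and $u=r+\log x$, and define
\[
u_0(z)=\lim_{x\to0}u(x,z),\qquad \psi_p=\sqrt2\,e^{-u_0/2}.
\]
The factor $\sqrt2$ makes $\psi_p^4h$ a unit round metric when $X$ is hyperbolic space.

\begin{theorem}\label{thm:two}
Let $\phi_1,\phi_2$ be smooth positive functions on $N$ such that $\phi_1^4h$ and $\phi_2^4h$ have positive scalar curvature. Then for every $p\in X$,
\[
\max_N\frac{\psi_p}{\phi_1}\cdot\max_N\frac{\psi_p}{\phi_2}\ \le\ 4\max_N\frac{\psi_p^2}{\phi_1\phi_2}.
\]
\end{theorem}

The constant does not depend on the filling. We will use the following consequence.

\begin{cor}\label{cor:two}
Suppose that $s\in C^\infty(N)$ satisfies $8(|\Delta_h s|+|\nabla s|^2)<R_h$. Then
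\[
\psi_p(z)\psi_p(z')\le4e^{-|s(z)-s(z')|}\max_N\psi_p^2\qquad\text{for all }z,z'\in N.
\]
In particular, $|s(z)-s(z')|\le\log4$ if $z$ and $z'$ are both maximum points of $\psi_p$.
\end{cor}

\begin{proof}
The hypothesis gives $(-8\Delta_h+R_h)e^{\pm s}>0$. Apply Theorem \ref{thm:two} with $\phi_1=e^{s}$ and $\phi_2=e^{-s}$.
\end{proof}

\subsection{Outline}
If $s$ is locally constant, Corollary \ref{cor:two} reduces to the theorem of Witten--Yau \cite{WY} that a boundary of positive scalar curvature is connected. Our proof starts from the approach of Cai--Galloway \cite{CG} to that theorem, in which the Busemann functions of two boundary components are added. We instead add the Busemann functions of two conformal metrics on the same boundary, and compare the sum with a function of $r$.

We first establish the basic properties of $\psi_p$. Propositions \ref{prop:lip}, \ref{prop:vol} and \ref{prop:sub} are known; see \cite{LQS} and \cite[Sections 3--5 and 9]{MWYZ}. We include short proofs. The first two follow \cite{MWYZ}.

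\section{The Boundary Function}

\begin{prop}\label{prop:lip}
The function $u$ is nondecreasing in $x$, and it converges uniformly to a Lipschitz function $u_0$ as $x\to0$.
\end{prop}

\begin{proof}
Monotonicity holds because $r$ is $1$-Lipschitz and $\log x$ is arclength on vertical lines. Shrink the collar so that it misses $p$, and put $t=-\log x$. As quadratic forms, $\nabla^2t=(1+O(x^2))(g_+-dt^2)$.

Let $q$ be a point of the collar where $r$ is differentiable. Follow the minimizing unit speed geodesic from $p$ to $q$ after it meets $\Sigma_\eps$ for the last time, and let $w=\dot t$. Initially $w\ge0$, and $\dot w=(1+O(x^2))(1-w^2)\geq0$. Hence $w\geq0$ throughout, and
\[
(1-w^2)^{\textstyle\cdot}=-2\big(1+O(e^{-2t})\big)(1-w^2)\,\dot t .
\]
Integration gives $1-w^2\le Cx^2$, with $C$ independent of $q$. Since $\nabla r(q)$ is the velocity of the geodesic, we obtain
\[
0\le\partial_xu=\frac{1-w}{x}\le Cx,\qquad |d_zu|^2_{h_x}=\frac{1-w^2}{x^2}\le C
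\]
almost everywhere. The proposition follows.
\end{proof}

Three properties are now immediate from the definition.
\begin{itemize}
\item The geodesic defining function of $\phi^4h$ is $(\phi^2+o(1))x$. So replacing $h$ by $\phi^4h$ replaces $\psi_p$ by $\psi_p/\phi$.
\item We have $|\log\psi_p-\log\psi_q|\le\frac12d(p,q)$.
\item An isometry of $g_+$ that extends smoothly to the boundary and preserves $h$ acts on the collar by $(x,z)\mapsto(x,\gamma z)$. If it fixes $p$, then it preserves $\psi_p$.
\end{itemize}

Define the Busemann function of $h$ by
\[
b_h=-\log a-d(\cdot,\Sigma_a)\qquad\text{on }X\setminus\{x<a\}.
\]
This is independent of $a\in(0,\eps]$, so it defines a function on all of $X$. It equals $-\log x$ on the collar.

\begin{prop}\label{prop:bus}
For all small $a$,
\begin{equation}\label{eq:bus}
\min_{\Sigma_a}u=\min_Nu_0=-b_h(p),\qquad\text{and so}\qquad \max_N\psi_p^2=2e^{b_h(p)}.
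\end{equation}
If $p=(x_0,z)$ lies in the collar, then $z$ is a maximum point of $\psi_p$.
\end{prop}

\begin{proof}
By definition $\min_{\Sigma_a}u=d(p,\Sigma_a)+\log a=-b_h(p)$, and we may let $a\to0$. If $p=(x_0,z)$, the vertical line through $p$ shows that $u_0(z)\le\log x_0=-b_h(p)$.
\end{proof}

\begin{prop}\label{prop:vol}
We have $\int_N\psi_p^6\,dv_h\le\omega_3$. If equality holds, then $X$ is isometric to $\mathbb H^4$.
\end{prop}

\begin{proof}
Given $\delta>0$, choose $a$ so that $u\le u_0+\delta$ for $x\le a$. Then $B(p,\varrho)$ contains the region $\{e^{u_0+\delta-\varrho}<x<a\}$. Since $dv_{g_+}=x^{-4}(1+O(x^2))\,dx\,dv_h$ and $\delta$ is arbitrary,
\[
\liminf_{\varrho\to\infty}e^{-3\varrho}\Vol B(p,\varrho)\ge\frac13\int_Ne^{-3u_0}\,dv_h=\frac1{24}\int_N\psi_p^6\,dv_h .
\]
In $\mathbb H^4$ the limit on the left is $\omega_3/24$. Both claims follow from the Bishop--Gromov theorem.
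\end{proof}

\begin{prop}\label{prop:sub}
In the weak sense on $(N,h)$,
\begin{equation}\label{eq:sub}
-8\Delta_h\psi_p+R_h\psi_p\le6\psi_p^5 .
\end{equation}
In particular, $E_h(\psi_p)\le6\int_N\psi_p^6\,dv_h$.
\end{prop}

\begin{proof}
Let $\phi\ge\psi_p$ be smooth, with equality at exactly one point $z$. We work in the collar of $h'=\phi^4h$ and mark the associated objects with primes. Then $u_0'\ge\log2$, with equality only at $z$. By \eqref{eq:bus}, the minimum of $u'$ on $\Sigma'_a$ is $\log 2$. Since $u'\geq u'_0$, it can only be attained at $(a,z)$.

Thus $u'=r+\log x'$ has a local minimum at $(a,z)$, and $r=\log(2/a)$ there. The Laplace comparison $\Delta r\le3\coth r$ holds in the barrier sense, so \eqref{eq:H} gives
\[
3+\tfrac14R_{h'}(z)a^2+O(a^3)\le3\coth\log(2/a)=3+\tfrac32a^2+O(a^4).
\]
Hence $R_{h'}(z)\le6$, which means that $-8\Delta_h\phi+R_h\phi\le6\phi^5$ at $z$.

This proves \eqref{eq:sub} in the viscosity sense. The function $6\psi_p^5-R_h\psi_p$ is Lipschitz, so locally it equals $-8\Delta_h v$ with $v\in C^2$. Then $\psi_p-v$ is subharmonic in the viscosity sense, and hence in the weak sense. The last claim follows by testing \eqref{eq:sub} against $\psi_p$.
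\end{proof}

\section{Comparing Two Busemann Functions}

The following observation is from \cite{CG}.

\begin{prop}\label{prop:CG}
If $R_h>0$, then $\Delta_{g_+}b_h\ge3$ on $X$ in the barrier sense.
\end{prop}

\begin{proof}
By \eqref{eq:H} we have $H>3$ on $\Sigma_a$ for all small $a$. Along an inward normal geodesic from $\Sigma_a$, the function $y=\Delta d(\cdot,\Sigma_a)$ starts at $-H<-3$ and satisfies the Riccati inequality $y'\le3-y^2/3$. So $y<-3$ up to the cut point. At cut points one uses Calabi's barriers in the usual way.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two}]
Let $b_i$ be the Busemann function of $\phi_i^4h$, and set
\[
F=\tfrac12(b_1+b_2)-2\log\cosh(r/2).
\]
Write $\theta=\tanh(r/2)$, so that $\coth r=(1+\theta^2)/(2\theta)$. By Laplace comparison,
\[
\Delta\big(2\log\cosh(r/2)\big)\le\tfrac12(1-\theta^2)+3\theta\coth r=2+\theta^2<3
\]
in the barrier sense. This also holds at $p$, where the function is smooth. Proposition \ref{prop:CG} now shows that $F$ is strictly subharmonic in the barrier sense, so it has no maximum in $X$.

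As $x\to0$ we have, uniformly on $N$,
\[
b_i=-\log x-2\log\phi_i+o(1),\qquad 2\log\cosh(r/2)=r-\log4+o(1).
\]
Therefore $F$ extends continuously to the boundary, with value
\[
-u_0-\log(\phi_1\phi_2)+\log4=\log\frac{2\psi_p^2}{\phi_1\phi_2}.
\]
On the other hand, \eqref{eq:bus} applied to the two metrics $\phi_i^4h$ gives
\[
F(p)=\log\Big(\frac12\max_N\frac{\psi_p}{\phi_1}\cdot\max_N\frac{\psi_p}{\phi_2}\Big).
\]
The inequality $F(p)\le\max_NF$ is the theorem.
\end{proof}

\part{Equivariant fillings for arbitrary finite groups}

\section{Existence of equivariant fillings}\label{sec:fill}

\begin{theorem}\label{thm:fill}
Let $\Gamma\subset O(4)$ be finite, and let $h$ be a $\Gamma$-invariant metric on $S^3$ with $R_h>0$. Then there is a Poincar\'e--Einstein metric $g_+$ on the open ball $B^4$ with conformal infinity $[h]$, and a smooth action of $\Gamma$ on $\overline B{}^4$ by isometries of $g_+$ that extends the action on $S^3$. The fixed set of $\Gamma$ in $B^4$ is nonempty and connected.
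\end{theorem}

When $\Gamma$ is nontrivial and acts freely on $S^3$, a filling with a fixed point is constructed in \cite{Lo}, and in \cite[Theorem 8.7 and Proposition 9.2]{MWYZ} for cyclic groups. For the general case we follow the degree argument of \cite[Section 8]{MWYZ}, and in addition keep track of the fixed set.

\subsection{Preliminaries}
We use the following theorem of Chow--Li \cite{CL}, which extends work of Marques \cite{Ma} and Bamler--Kleiner \cite{BK}.

\begin{theorem}[Chow--Li]\label{thm:CL}
Let $G$ be a finite group of diffeomorphisms of a closed connected orientable three-manifold. The space of $G$-invariant metrics of positive scalar curvature is empty or contractible.
\end{theorem}

Let $h_{\rm rd}$ be the round metric. Each conformal class on $S^3$ contains exactly one metric of the form $h_A=h_{\rm rd}(e^A\cdot,\cdot)$ with $A$ symmetric and trace-free. These fields $A$ form a vector space $\mc A$ on which $O(4)$ acts linearly. Let $\mc P\subset\mc A$ be the open set of Yamabe-positive classes.

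Let $\mc E$ be the moduli space of smoothly conformally compact Einstein metrics on $B^4$ with conformal infinity in $\mc P$, modulo diffeomorphisms that are the identity on $S^3$. It is a Hausdorff space in the $C^\infty$ topology, $O(4)$ acts on it by pullback, and the boundary map $\Pi\colon\mc E\to\mc P$ is equivariant. We quote five facts.

\begin{itemize}
\item[(E1)] If $\Pi(e_i)$ converges in $\mc P$, then $e_i$ has a convergent subsequence in $\mc E$. See \cite[Theorem 7.2 and the proof of Proposition 8.5]{MWYZ} or \cite[Theorem 2.2]{Lo}.

\item[(E2)] Let $[g]\in\mc E$ and $A_0=\Pi[g]$, and let $x$ be the geodesic defining function of $h_{A_0}$. Put $T_A=g+\zeta(x)x^{-2}(h_A-h_{A_0})$, where $\zeta$ is a cutoff function in the collar, and
\[
\mc G(A,k)=\Ric_{T_A+k}+3(T_A+k)+\delta^*_{T_A+k}\mathrm B_{T_A}(k),
\]
where $\mathrm B$ is the Bianchi operator. This is a smooth map from a neighborhood of $(A_0,0)$ in $\mc A\times\mc S$ to $\mc S'$, where $\mc S$ and $\mc S'$ are weighted H\"older spaces of decaying symmetric $2$-tensors. Near $(A_0,0)$, the map $(A,k)\mapsto[T_A+k]$ is a homeomorphism from $\mc G^{-1}(0)$ onto a neighborhood of $[g]$. Here $T_A+k$ is made smoothly conformally compact by a diffeomorphism that is $C^1$ up to $S^3$ and the identity there. See \cite[Proposition 8.1 and Remark 8.2]{MWYZ}.

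\item[(E3)] At $(A_0,0)$, the operator $D_k\mc G$ is Fredholm of index zero, and its range is the $L^2$-annihilator of its kernel. The full derivative $D\mc G$ is surjective. See \cite[Proposition 8.4 and Claim 8.6]{MWYZ}.

\item[(E4)] The fiber $\Pi^{-1}(0)$ consists of the hyperbolic metric alone, and $D_k\mc G$ is invertible there. See \cite[Step 5 of Proposition 8.5]{MWYZ}.

\item[(E5)] An isometry of a Poincar\'e--Einstein metric that extends to the identity on $S^3$ is the identity. See \cite[proof of Proposition 6.6]{MWYZ}.
\end{itemize}
The boundary metrics in \cite[Section 8]{MWYZ} are assumed to have a cyclic symmetry, but the proofs of (E2) and (E3) make no use of it. These two statements belong to the general deformation theory of \cite{An08,Bi,Lee}.

\subsection{The degree argument}

\begin{proof}[Proof of Theorem \ref{thm:fill}]
A superscript $\Gamma$ will denote a fixed set.

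\smallskip
\noindent\textbf{Step 1.} \emph{Invariant charts.}
Let $[g]\in\mc E^\Gamma$. Each $\gamma\in\Gamma$ then extends to an isometry of $g$. By (E5) the extension is unique, so the extensions form an action of $\Gamma$. This action preserves $x$, and hence $T_A$, $\mc G$ and the chart in (E2) are equivariant. Near $[g]$, the space $\mc E^\Gamma$ is therefore the zero set of
\[
\mc G\colon\mc A^\Gamma\times\mc S^\Gamma\to(\mc S')^\Gamma .
\]

All the metrics $T_A+k$ in this zero set are invariant under one and the same action on $B^4$. So the homeomorphism type of the fixed set in $B^4$ is locally constant on $\mc E^\Gamma$. Let $\mc F\subset\mc E^\Gamma$ be the set of classes for which this fixed set is nonempty and connected. Then $\mc F$ is open and closed in $\mc E^\Gamma$. It contains the hyperbolic metric, for which the action is linear.

Let $\mc N$ be the kernel of $D_k\mc G$ on $\mc S$. By (E3) and averaging, the restriction of $D_k\mc G$ to $\mc S^\Gamma$ has kernel $\mc N^\Gamma$, and its range is the annihilator of $\mc N^\Gamma$ in $(\mc S')^\Gamma$. So it has index zero. Averaging also shows that $D\mc G$ maps $\mc A^\Gamma\times\mc S^\Gamma$ onto $(\mc S')^\Gamma$. Consequently there is a finite dimensional subspace $V\subset\mc A^\Gamma$ such that $D\mc G$ maps $V\times\mc S^\Gamma$ onto $(\mc S')^\Gamma$. After shrinking the chart, surjectivity and the index condition hold at all of its points.

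\smallskip
\noindent\textbf{Step 2.} \emph{Reduction to finite dimensions.}
By Theorem \ref{thm:CL}, there is a polygonal path $K\subset\mc P^\Gamma$ from $0$ to the class of $h$. By (E1), the set $\mc K=\mc F\cap\Pi^{-1}(K)$ is compact. Cover it by finitely many charts from Step 1, and let $W\subset\mc A^\Gamma$ be spanned by $K$ and the corresponding spaces $V$. The implicit function theorem shows that, within these charts, $\mc F\cap\Pi^{-1}(W)$ is a topological manifold of dimension $\dim W$.

Let $\Omega\subset W\cap\mc P$ be a thin connected open neighborhood of $K$. By (E1), if $\Omega$ is thin enough, then $\mc Z=\mc F\cap\Pi^{-1}(\Omega)$ is covered by our charts, and $\Pi\colon\mc Z\to\Omega$ is proper. By (E4), the point $0$ has exactly one preimage, and $\Pi$ is a local homeomorphism there. So $\Pi\colon\mc Z\to\Omega$ has degree one modulo $2$, and it is therefore onto. Any preimage of the class of $h$ is the required filling.
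\end{proof}

\part{Yamabe invariant of closed three-manifolds}

\section{Trees of Spheres}

From now on, $\mc O=M/G=\tM/\Lambda$ and $n$ are as in Theorem \ref{thm:orb}. We may assume that $M$ is orientable. Indeed, replacing $M$ by its orientation cover, and $G$ by the group of all lifts, changes neither $\mc O$ nor $\Lambda$.

\subsection{The Decomposition}
The equivariant sphere theorem \cite{MY,MSY} provides a $G$-invariant finite union of disjoint embedded spheres such that cutting along them and attaching balls leaves only irreducible components. By \eqref{eq:sum}, these components are spherical space forms. Replace each sphere by the two boundary spheres of a thin invariant collar. This only adds components diffeomorphic to $S^3$.

The action of $G$ extends over the balls, and the original action is recovered by an equivariant connected sum \cite[Section 2.3]{DL}. By Dinkelbach--Leeb \cite[Theorem E]{DL}, every smooth finite group action on a spherical space form is conjugate to an isometric action. So the components carry a $G$-invariant metric of constant curvature one.

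Lifting to the universal cover, we find that $\tM$ is a $\Lambda$-equivariant connected sum of unit spheres $S_v$. They are indexed by the vertices of a locally finite tree $T$, and there is one neck for each edge. The group $\Lambda$ acts on $T$ with finitely many orbits. The stabilizer $\Gamma_v$ of a vertex is finite and acts orthogonally on $S_v$. Each edge joins a collar to one of the original pieces, so adjacent vertices lie in different orbits. Every finite subgroup of $\Lambda$ therefore fixes a vertex, and
\[
n=\max_v|\Gamma_v| .
\]

Now perform the connected sums by the method of Gromov--Lawson \cite{GL}, using small disjoint balls and rotationally symmetric necks. For each $\ell\ge1$ this gives a $\Lambda$-invariant metric $h^\ell$ of positive scalar curvature. In this metric, $\tM$ is a union of compact cores $C_v$, which do not depend on $\ell$, joined by round cylinders $S^2\times[0,\ell]$ of a fixed radius. By rotational symmetry, $C_v$ together with its adjacent cylinders is conformal to a domain in $S_v$.

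\subsection{The Lower Bound}
The next proposition is an equivariant version of Kobayashi's inequality \cite{Ko}.

\begin{prop}\label{prop:lower}
We have $\sigma(\mc O)\ge n^{-2/3}\sigma(S^3)$.
\end{prop}

\begin{proof}
Let $\eta_v$ equal $1$ on $C_v$, equal $\cos(\pi t/2\ell)$ on the adjacent cylinders, where $t$ is the distance along the cylinder from $C_v$, and vanish elsewhere. Then $\sum\eta_v^2=1$ and $\sum|\nabla\eta_v|^2\le C\ell^{-2}$. The support of $\eta_v$ modulo $\Gamma_v$ is a subset of $\mc O$.

Let $f$ be a function on $\mc O$. The sharp Sobolev inequality on $S_v$ gives
\[
E_{h^\ell}(\eta_vf)\ge|\Gamma_v|^{-2/3}\sigma(S^3)\|\eta_vf\|_{L^6}^2,
\]
with all integrals taken over $\mc O$. The scalar curvature of $h^\ell$ has a positive lower bound independent of $\ell$. Summing over the orbits of vertices, we get
\[
(1+C\ell^{-2})E_{h^\ell}(f)\ge\sum_vE_{h^\ell}(\eta_vf)\ge n^{-2/3}\sigma(S^3)\sum_v\|\eta_v^2f^2\|_{L^3}\ge n^{-2/3}\sigma(S^3)\|f\|_{L^6}^2 .
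\]
Let $\ell\to\infty$.
\end{proof}

\subsection{Coverings}
We also need a form of Aubin's lemma on coverings \cite{Au,AN}.

\begin{prop}\label{prop:push}
Let $h$ be a metric on $\mc O$ with $R_h>0$, and let $\Lambda'\subset\Lambda$ be a subgroup. If $f\ge0$ is a nonzero Lipschitz function with compact support on $\tM/\Lambda'$, then $Y(\mc O,[h])\le Q_h(f)$. The inequality is strict if $\Lambda'\neq\Lambda$ and $f>0$ everywhere.
\end{prop}

\begin{proof}
Lift $f$ to $\tM$, and let $f_i=f\circ\lambda_i$, where the $\lambda_i$ represent the cosets in $\Lambda'\backslash\Lambda$. The locally finite sum $\bar f=(\sum f_i^6)^{1/6}$ defines a function on $\mc O$ with the same $L^6$ norm as $f$. Since the $\ell^6$ norm is bounded by the $\ell^2$ norm,
\[
\bar f^2\le\sum f_i^2,\qquad|\nabla\bar f|^2\le\sum|\nabla f_i|^2\quad\text{almost everywhere}.
\]
Hence $E_h(\bar f)\le E_h(f)$. The first inequality is strict wherever two of the $f_i$ are positive.
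\end{proof}

\section{Constructing the Test Function}

\begin{theorem}\label{thm:upper}
Every metric $h$ on $\mc O$ satisfies $Y(\mc O,[h])\le n^{-2/3}\sigma(S^3)$.
\end{theorem}

We may assume that $Y(\mc O,[h])>0$. The first eigenfunction of the conformal Laplacian is $G$-invariant, so after a conformal change we may also assume that $R_h>0$. Fix a vertex $v_0$ whose stabilizer $\Gamma=\Gamma_{v_0}$ has order $n$. Below, $L$ is a large integer, and all constants are independent of $L$.

\subsection{Closing Up the Universal Cover}
By Theorem \ref{thm:CL}, there is a smooth path $h_t$, $t\in[0,1]$, of $\Lambda$-invariant metrics of positive scalar curvature on $\tM$ such that $h_0=h$ and $h_1$ is the metric $h^\ell$ with $\ell=1$.

Define a depth function $\tau$ on $\tM$ as follows. On $C_v$, let $\tau$ be the distance from $v_0$ to $v$ in $T$. On each cylinder, interpolate by one fixed monotone function of the axial coordinate that is constant near both ends. Then $\tau$ is smooth, proper and $\Gamma$-invariant. Up to $\Lambda$ and additive constants it has only finitely many local models. So its first two derivatives are bounded, uniformly with respect to all the metrics $h_t$.

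Let $N_L$ be the Gromov--Lawson connected sum of those spheres $S_v$ whose depth is at most $3L$. Thus, at depth $3L$, the balls belonging to outgoing edges are left in place. The manifold $N_L$ is diffeomorphic to $S^3$, and it carries an action of $\Gamma$ and the metric $h_1$. It contains the region $\{\tau<3L\}$ of $\tM$, and we extend $\tau$ by the constant $3L$.

Fix a smooth $\chi\colon[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Define a $\Gamma$-invariant metric on $N_L$ by
\[
g_L(y)=h_{\chi(\tau(y)/L)}(y).
\]
It equals $h$ on $\{\tau\le L\}$ and $h_1$ on $\{\tau\geq 2L\}$. At each point in between, its $2$-jet is within $O(1/L)$ of the $2$-jet of one of the metrics $h_t$. Hence, for large $L$,
\begin{equation}\label{eq:unif}
R_{g_L}\ge c>0,\qquad|\nabla\tau|+|\Delta\tau|\le C\qquad\text{on }(N_L,g_L).
\end{equation}

We call the components of $N_L\setminus C_{v_0}$ \emph{branches}. They are open sets, one for each edge at $v_0$, and $\Gamma$ permutes them.

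\begin{prop}\label{prop:branch}
If a branch $B$ is $\Gamma$-invariant, then $\Gamma$ fixes a point of $N_L\setminus B$.
\end{prop}

\begin{proof}
Consider the $\Gamma$-fixed vertices of depth at most $3L$ that do not belong to $B$. One of them is $v_0$. Choose such a vertex $v$ of maximal depth. The neck at $S_v$ that leads toward $B$ is invariant, so $\Gamma$ fixes the point $y\in S_v$ at which it is attached. As $\Gamma$ acts orthogonally, it also fixes $-y$.

If $-y$ lay in a ball used for another neck of $N_L$, then that neck would be invariant. It would lead to a deeper fixed vertex outside $B$, contrary to the choice of $v$. So $-y$ is a point of $N_L\setminus B$.
\end{proof}

\subsection{Locating the Maximum}
By \cite[Theorem E]{DL}, the action of $\Gamma$ on $N_L$ is conjugate to an orthogonal action on $S^3$. Theorem \ref{thm:fill} therefore gives an equivariant filling $X$ of $(N_L,[g_L])$ whose fixed set $X^\Gamma$ is nonempty and connected. We form the functions $\psi_p$ with respect to $g_L$. They are $\Gamma$-invariant for $p\in X^\Gamma$.

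\begin{prop}\label{prop:locate}
There is a constant $D$, independent of $L$, such that for some $p\in X^\Gamma$ the function $\psi_p$ has a maximum point in $\{\tau\le D\}$.
\end{prop}

\begin{proof}
For a branch $B$, let $\tau_B$ equal $\tau$ on $B$ and $0$ elsewhere. This function is smooth because $\tau$ vanishes near $C_{v_0}$. By \eqref{eq:unif}, there is a $\delta>0$, independent of $L$ and $B$, such that $s=\delta\tau_B$ satisfies the hypothesis of Corollary \ref{cor:two}. Put $D=\delta^{-1}\log4$.

Let $Z(p)$ be the set of maximum points of $\psi_p$, and suppose that $Z(p)\subset\{\tau>D\}$ for every $p\in X^\Gamma$. If $Z(p)$ contained a point $z$ of a branch $B$ and a point $z'\notin B$, then
\[
s(z)-s(z')=\delta\tau(z)>\log4,
\]
contrary to Corollary \ref{cor:two}. So $Z(p)$ lies in a single branch $B(p)$. This branch is $\Gamma$-invariant because $Z(p)$ is.

Since $\psi_p$ depends continuously on $p$ in the uniform norm, $B(p)$ is locally constant. Since $X^\Gamma$ is connected, $B(p)$ is one branch $B$ for all $p\in X^\Gamma$. Proposition \ref{prop:branch} gives a fixed point $z\in N_L\setminus B$. For small $x_0$, the point $p=(x_0,z)$ of the collar lies in $X^\Gamma$, and $z\in Z(p)$ by Proposition \ref{prop:bus}. This contradicts $Z(p)\subset B$.
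\end{proof}

\begin{remark}\label{rem:free}
Suppose that $\mc O$ is an orientable manifold. If $n=1$, Theorem \ref{thm:upper} is Aubin's bound $Y\le\sigma(S^3)$. If $n>1$, then $\Gamma$ acts freely on $N_L$ and preserves no branch, so the proof above ends with its second paragraph. It then needs only one fixed point in $X$, and the fillings of \cite{Lo} can be used in place of Theorem \ref{thm:fill}.
\end{remark}

\subsection{Cutting Off}
Let $p$ be given by Proposition \ref{prop:locate}, and write $\psi=\psi_p$. Let $m=\max\psi=\psi(z)$, where $\tau(z)\le D$. Propositions \ref{prop:vol} and \ref{prop:sub}, together with \eqref{eq:unif}, give
\begin{equation}\label{eq:L2}
c\int_{N_L}\psi^2\le E_{g_L}(\psi)\le6\int_{N_L}\psi^6\le6\omega_3 .
\end{equation}

\begin{prop}\label{prop:mass}
There is a constant $c'>0$ such that $\int_{\{\tau\le L/2\}}\psi^6\ge c'$ for all large $L$.
\end{prop}

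\begin{proof}
From \eqref{eq:L2} and $\int\psi^6\le m^4\int\psi^2$ we get $m^4\ge c/6$. Choose $\kappa>0$, depending only on $c$ and $h$, so that $\varrho=\kappa m^{-2}$ is below a fixed scale on which $(\tM,h)$ has uniformly controlled coordinates. For large $L$, the ball $B(z,\varrho)$ lies in $\{\tau\le L/2\}$, where $g_L=h$.

By \eqref{eq:sub}, on this ball we have
\[
-\Delta\psi\le\tfrac34m^4\psi=\tfrac34\kappa^2\varrho^{-2}\psi .
\]
Rescale the ball to unit size and apply the local maximum estimate for subsolutions \cite[Theorem 8.17]{GT}. This gives
\[
m^6\le C\varrho^{-3}\int_{B(z,\varrho)}\psi^6 .
\]
Since $m^6\varrho^3=\kappa^3$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Let $\eta=1-\chi(2\tau/L)$ and $f=\eta\psi$. The function $f$ is $\Gamma$-invariant and supported in $\{\tau\le L\}$, so we may regard it as a compactly supported function on $(\tM,h)$. Test \eqref{eq:sub} against $\eta^2\psi$. H\"older's inequality, Proposition \ref{prop:vol} and \eqref{eq:L2} give
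\begin{align*}
E_h(f)&\le6\int f^2\psi^4+8\int|\nabla\eta|^2\psi^2\\
&\le6\omega_3^{2/3}\|f\|_{L^6}^2+CL^{-2}.
\end{align*}
Since $\eta=1$ on $\{\tau\le L/2\}$, Proposition \ref{prop:mass} bounds $\|f\|_{L^6}$ from below. Hence $Q_h(f)\le\sigma(S^3)+CL^{-2}$ on $\tM$.

Passing to $\tM/\Gamma$ multiplies $Q_h(f)$ by $n^{-2/3}$. Proposition \ref{prop:push} with $\Lambda'=\Gamma$ therefore gives
\[
Y(\mc O,[h])\le n^{-2/3}\big(\sigma(S^3)+CL^{-2}\big).
\]
Let $L\to\infty$.
\end{proof}

\section{Rigidity}

\begin{proof}[Proof of Theorem \ref{thm:orb}]
Proposition \ref{prop:lower} and Theorem \ref{thm:upper} give $\sigma(\mc O)=n^{-2/3}\sigma(S^3)$. If $h$ has constant positive curvature, then $\tM$ is a round sphere and $n=|\Lambda|$. Lifting test functions to $\tM$ shows that $[h]$ attains $\sigma(\mc O)$.

Conversely, suppose that $Y(\mc O,[h])=\sigma(\mc O)$. We may assume that $R_h>0$. There are two cases.

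\smallskip
\noindent\textbf{Case I.} \emph{$\Lambda$ is infinite.}
By \eqref{eq:sum}, the group $\pi_1(M)$ is residually finite. So it contains a subgroup $\Lambda_0$ that is normal in $\Lambda$, with $n<[\Lambda:\Lambda_0]<\infty$. Then $\Lambda'=\Lambda_0\Gamma$ is a proper subgroup of $\Lambda$ of finite index, and it contains $\Gamma$. The orbifold $\mc O'=\tM/\Lambda'$ is a finite quotient of the closed manifold $\tM/\Lambda_0$, and it has the same value of $n$ as $\mc O$.

In dimension three, the infimum of $Q_h$ over functions invariant under a finite group of isometries is attained by a smooth positive function \cite{HV}. Let $f$ be such a minimizer on $\mc O'$. Proposition \ref{prop:push}, and Theorem \ref{thm:upper} applied to $\mc O'$, give
\[
Y(\mc O,[h])<Q_h(f)=Y(\mc O',[h])\le n^{-2/3}\sigma(S^3).
\]
This is a contradiction.

\smallskip
\noindent\textbf{Case II.} \emph{$\Lambda$ is finite.}
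Now $\tM$ is diffeomorphic to $S^3$, the action of $\Lambda$ is conjugate to an orthogonal one, and $n=|\Lambda|$. We argue as in \cite[Theorem 9.3]{MWYZ}. Take the filling of Theorem \ref{thm:fill} and a fixed point $p$. Since $\psi_p$ descends to $\mc O$, Propositions \ref{prop:vol} and \ref{prop:sub} give
\[
\sigma(S^3)=n^{2/3}\,Y(\mc O,[h])\le Q_h(\psi_p)\le6\Big(\int_{\tM}\psi_p^6\Big)^{2/3}\le\sigma(S^3).
\]
So equality holds in Proposition \ref{prop:vol}, and the filling is hyperbolic space. Its conformal infinity $(\tM,[h])$ is then the round conformal sphere. A finite group of conformal transformations of the sphere preserves a round metric, so $[h]$ contains a $\Lambda$-invariant metric of constant positive curvature.
\end{proof}

\end{document}
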